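\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\bbA}{\mathbb A}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bG}{\mathbf G}
\newcommand{\bT}{\mathbf T}
\newcommand{\bU}{\mathbf U}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fn}{\mathfrak n}
\newcommand{\cW}{\mathcal W}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\HS}{\mathrm{HS}}

\numberwithin{equation}{section}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Assumptions}[equation]{Assumptions}

\title[Cusp Forms of Arbitrary Lattices]{On the Cusp Forms of Arbitrary Lattices in an almost Simple Lie Group}
\author{Claude}
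\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every non-uniform lattice in an almost simple Lie group, arithmetic or not, has a cofinal tower of subgroups along which the cusp forms of every $K$-type satisfy the limit multiplicity formula and attain, in the limit, the full density of Weyl's law. The analytic input is an estimate in the cusps which is uniform over all subgroups of finite index. For arithmetic groups we also show that the Hecke algebra acts through a finite dimensional quotient on the forms orthogonal to those of congruence or metaplectic origin.
\end{abstract}

\maketitle

\section{Introduction}

Selberg \cite{Sel} asked whether a non-compact locally symmetric space of finite volume has as many cusp forms as Weyl's law allows. For congruence subgroups much is known. Weyl's law was proved in wide generality in \cite{Mul, LV}, and limit multiplicity formulas in \cite{DH2, FLM, FL}. Moy and Mui\'c \cite{MM}, building on \cite{Muic}, constructed newforms from supercuspidal representations. All these arguments are adelic. For other lattices the work of Phillips and Sarnak \cite{PS} (see also \cite{Luo}) suggests that cusp forms may be very scarce. In this paper we prove that they become abundant on suitable finite covers, for every lattice.

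\medskip

Let $G$ be a connected, linear, non-compact, almost simple real Lie group with Lie algebra $\mathfrak g$. Let $K$ be a maximal compact subgroup, $X=G/K$, and $d=\dim X$. Fix a non-uniform lattice $\Gamma\subset G$. After passing to a subgroup of finite index, we assume that $\Gamma$ is torsion free. A proper parabolic subgroup $P$ with unipotent radical $N_P$ is \emph{cuspidal} if $\Gamma\cap N_P$ is cocompact in $N_P$. For $\Gamma'\subset\Gamma$ of finite index, $L^2_{cusp}(\Gamma'\backslash G)$ is the space of square integrable functions whose constant terms along all cuspidal $P$ vanish. We write $m_{\Gamma'}(\pi)$ for the multiplicity of $\pi\in\hat G$ in this space.

The Killing form and the Cartan involution give an inner product on $\mathfrak g$ and a metric on $X$. Haar measure on $G$ is the product of the Riemannian measure on $X$ and the probability measure on $K$, and $\mu_{Pl}$ is the corresponding Plancherel measure. Put $\Delta=-\sum X_i^2$, where $(X_i)$ is an orthonormal basis of $\mathfrak g$. For $\delta\in\hat K$ and $\pi\in\hat G$, the operator $\Delta$ acts on the isotypic subspace $\pi(\delta)$ by a scalar $\lambda(\pi,\delta)\ge0$. Let $\hat G(\delta,T)$ be the set of $\pi$ with $\pi(\delta)\neq0$ and $\lambda(\pi,\delta)\le T^2$. For a Borel set $A\subset\hat G$, set
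\begin{equation}\label{measures}
\begin{aligned}
\mu_{\Gamma',\delta}(A)&=\vol(\Gamma'\backslash G)^{-1}\sum_{\pi\in A}m_{\Gamma'}(\pi)\dim\pi(\delta),\\
\mu_\delta(A)&=\int_A\dim\pi(\delta)\,d\mu_{Pl}(\pi).
\end{aligned}
\end{equation}
Weyl's law for the cusp forms of $\Gamma'$ is the assertion that $\mu_{\Gamma',\delta}(\hat G(\delta,T))\sim c_\delta T^d$. Here $c_\delta=(2\pi)^{-d}b_d(\dim\delta)^2$, and $b_d$ is the volume of the unit ball in $\bbR^d$.

Let $E=\bbC[\Gamma'\backslash\Gamma]$ be the permutation representation of $\Gamma$. Let $E_c$ be the orthogonal complement of the sum of the spaces $E^{\Gamma\cap N_P}$, over all cuspidal $P$. It is $\Gamma$-stable. Set
\begin{equation}\label{theta}
\theta(\Gamma')=\dim E_c/\dim E .
\end{equation}
We consider sequences $(\Gamma_n)$ of subgroups of finite index in $\Gamma$ subject to the following conditions.

\begin{Assumptions}\label{assumptions}\
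\begin{itemize}
\item[(i)] For each $\gamma\ne1$ in $\Gamma$, the proportion of points of $\Gamma_n\backslash\Gamma$ fixed by $\gamma$ tends to $0$.
\item[(ii)] $\theta(\Gamma_n)\to1$.
\end{itemize}
\end{Assumptions}

\begin{Thm}\label{main} Let $\delta\in\hat K$.
\begin{itemize}
\item[(i)] For every $\varepsilon>0$ there is $T_0=T_0(\Gamma,\delta,\varepsilon)$ such that, for all subgroups $\Gamma'\subset\Gamma$ of finite index and all $T\ge T_0$,
$$
\theta(\Gamma')-\varepsilon\ \le\ \frac{\mu_{\Gamma',\delta}(\hat G(\delta,T))}{c_\delta T^d}\ \le\ 1+\varepsilon .
$$
\item[(ii)] Let $A$ be a Borel subset of some $\hat G(\delta,T)$, with closure $\overline A$ and interior $A^\circ$ in the Fell topology. Under Assumption \ref{assumptions}(i),
$$\limsup_n\mu_{\Gamma_n,\delta}(A)\le\mu_\delta(\overline A).$$
Under both assumptions we also have $\liminf_n\mu_{\Gamma_n,\delta}(A)\ge\mu_\delta(A^\circ)$.
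\item[(iii)] Suppose that $G$ has real rank one and that Assumption \ref{assumptions}(ii) holds. Then the $\delta$-isotypic part of the non-cuspidal discrete spectrum of $L^2(\Gamma_n\backslash G)$ has dimension $o(\vol(\Gamma_n\backslash G))$.
\end{itemize}
\end{Thm}

\begin{Thm}\label{tower} Every $\Gamma$ has a decreasing sequence of normal subgroups $\Gamma_n$ of finite index which satisfies Assumptions \ref{assumptions} and is cofinal, that is, every subgroup of finite index contains some $\Gamma_n$.
\end{Thm}

Theorem \ref{main} is proved in Section \ref{sec-proof}, and Theorem \ref{tower} in Sections \ref{sec-finite} and \ref{sec-examples}. Together they give the cuspidal limit multiplicity formula along a cofinal tower in every non-uniform lattice. In real rank one, which covers all non-arithmetic lattices, they give it for the whole discrete spectrum. For Weyl's law they have the following consequence.

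\begin{Cor}\label{virtual} For every small $\varepsilon>0$ there is a normal subgroup $\Gamma'\subset\Gamma$, of index at most $(1/\varepsilon)^{C\log\log(1/\varepsilon)}$ with $C=C(\Gamma)$, such that
$$
\liminf_{T\to\infty}\frac{\mu_{\Gamma',\delta}(\hat G(\delta,T))}{c_\delta T^d}\ge1-\varepsilon\qquad\text{for all }\delta\in\hat K .
$$
In particular, $\Gamma'$ has infinitely many independent cusp forms of every $K$-type.
\end{Cor}

\begin{proof} Combine Theorem \ref{main}(i) with Corollary \ref{index}.
\end{proof}

For a fixed arithmetic group, the upper bound in Theorem \ref{main}(i) is due to Donnelly \cite{Don}. Deitmar and Hoffmann \cite{DH1} obtained a uniform upper bound for congruence subgroups which contain a principal congruence subgroup with bounded index. Our bound has no condition on $\Gamma$ or $\Gamma'$. The limit multiplicity problem goes back to DeGeorge and Wallach \cite{DW}. See \cite{Del, ABB} for cocompact lattices and \cite{Sav} for discrete series.

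Three ideas are borrowed. Selberg observed that twisting by a representation without invariants at the cusps removes the continuous spectrum. The use of cuspidal representations at finite places is the method of \cite{Muic, MM}; we use only finite groups, so no adelic structure is needed. Finally, bounding the number of small non-zero eigenvalues uniformly over finite quotients (Lemma \ref{roots}) is in the spirit of L\"uck \cite{Luck}.

In Section \ref{sec-hecke} we describe the Hecke operators and the newforms of non-congruence arithmetic groups (Theorem \ref{hecke} and Corollary \ref{induced}). For example, if $\Gamma\subset SL_2(\bbZ)$ has finite index, then all but finitely many Hecke double cosets annihilate every form orthogonal to the congruence forms. This extends the results of Serre, Thompson \cite{Tho} and Berger \cite{Ber} on the operators $T_p$.

We do not decide whether Weyl's law holds exactly for any given non-congruence lattice, and we do not treat the residual spectrum in higher rank.

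\section{Proof of Theorem \ref{main}}\label{sec-proof}

We first recall reduction theory. In real rank one it is due to Garland and Raghunathan \cite{GR}. In higher rank $\Gamma$ is arithmetic \cite{Mar}, and we use \cite{Bor}.

There are finitely many $\Gamma$-conjugacy classes of cuspidal parabolic subgroups. Let $P_0=N_0A_0M_0$ be a minimal one, where $A_0$ is its split component (taken over $\bbQ$ in higher rank). Let $\Sigma_0$ be the simple roots of $A_0$ in $\fn_0=\operatorname{Lie}N_0$. A Siegel set is
$$
\fS=\omega A_0(t)K,\qquad A_0(t)=\{a\in A_0:\ a^\alpha\ge t\text{ for all }\alpha\in\Sigma_0\},
$$
with $\omega\subset N_0M_0$ compact and $t>0$. Finitely many Siegel sets, attached to various $P_0$, cover $\Gamma\backslash G$. For each $\fS$ the set $\{\gamma\in\Gamma:\gamma\fS\cap\fS\neq\emptyset\}$ is finite. Each $\alpha\in\Sigma_0$ determines a cuspidal $P_\alpha\supset P_0$, and the Lie algebra $\fn_\alpha$ of its unipotent radical $N_\alpha$ is the sum of the root spaces of the roots which involve $\alpha$. In the coordinates $x=pak$ on $\fS$, Haar measure is $\prod_\beta a^{-\beta}\,dp\,da\,dk$. Here and below $\beta$ runs over the roots in $\fn_0$, with multiplicity.

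We also use three facts about a lattice $\Lambda$ in a simply connected nilpotent Lie group $N$ (\cite{Rag1}, Chapter II). The set $\log\Lambda$ lies in a lattice of $\operatorname{Lie}N$. There are $u_1,\dots,u_m\in\Lambda$ with $\Lambda=u_1^{\bbZ}\cdots u_m^{\bbZ}$. And $\Lambda$ meets each term of the lower central series of $N$ in a lattice.

\medskip

In this section, constants do not depend on $\Gamma'$. Let $\rho$ be the action of $\Gamma$ on $E=\bbC[\Gamma'\backslash\Gamma]$. For a $\Gamma$-stable subspace $F\subset E$, let $L^2(F)$ be the space of functions $\varphi:G\to F$ with $\varphi(\gamma g)=\rho(\gamma)\varphi(g)$ and $\int_{\Gamma\backslash G}|\varphi|^2<\infty$. We write $R$ for right translation. Then
$$
L^2(\Gamma'\backslash G)=L^2(E)=L^2(E_c)\oplus L^2(E_c^\perp).
$$
The constant term $\varphi_P(g)$ is the mean of $\varphi(ng)$ over $(\ker\rho\cap N_P)\backslash N_P$, and $\varphi$ is cuspidal when all $\varphi_P$ vanish. Let $\Pi$ be the orthogonal projection onto the cuspidal subspace.

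\begin{Lem}\label{cuspidal} The constant term $\varphi_P$ takes values in $E^{\Gamma\cap N_P}$. Hence $L^2(E_c)$ consists of cuspidal functions.
\end{Lem}

\begin{proof} For $\gamma\in\Gamma\cap N_P$, left multiplication by $\gamma$ is a measure preserving map of $(\ker\rho\cap N_P)\backslash N_P$. So $\varphi_P(g)=\rho(\gamma)\varphi_P(g)$.
\end{proof}

For $0<r\le1$ let $B_r=\{g\in G:\operatorname{dist}(gK,K)\le r\}$.

\begin{Lem}\label{overlap} Let $\fS$ be a Siegel set and $x=pak\in\fS$. The fibres of $xB_r\to\Gamma\backslash G$ have at most $C\,V_r(a)$ elements, where $V_r(a)=\prod_\beta(1+ra^\beta)$ and $C$ depends only on $\Gamma$ and $\fS$.
\end{Lem}

\begin{proof} There is a Siegel set $\fS'$ with $\fS B_1\subset(\Gamma\cap N_0)\fS'$. Fix $y\in xB_r$. By the finiteness property of $\fS'$, the elements $\gamma\in\Gamma$ with $\gamma y\in xB_r$ lie in boundedly many cosets $(\Gamma\cap N_0)\gamma$.

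If $\gamma$ and $u\gamma$ are two such elements, with $u\in\Gamma\cap N_0$, then $u$ moves $xK$ by at most $4r$. Thus $a^{-1}p^{-1}upa$ lies in $N_0\cap B_{4r}$, and its logarithm is $O(r)$. Since $a^{-1}pa$ stays in a compact set, $\Ad(a^{-1})\log u=O(r)$. So $\log u$ is a point of a fixed lattice in a box with sides $O(ra^\beta)$. There are $O(V_r(a))$ such points.
\end{proof}

The uniformity in $\Gamma'$ comes from the next observation.

\begin{Lem}\label{roots} For $u\in\Gamma$ and $s>0$, the operator $\rho(u)$ has at most $s\dim E$ eigenvalues $z$ with $0<|1-z|\le s$.
\end{Lem}

\begin{proof} The operator $\rho(u)$ is a permutation matrix. On a cycle of length $l$ its eigenvalues are $e^{2\pi ij/l}$ with $-l/2<j\le l/2$. Since $|1-e^{2\pi ij/l}|\ge4|j|/l$, at most $sl/2$ values $j\neq0$ qualify.
\end{proof}

Let $h\in C_c^\infty(G)$ be supported in $B_r$. For $Y\in\mathfrak g$ put $L_Yh(g)=\frac d{dt}h(\exp(-tY)g)|_{t=0}$, and set
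$$
|h|_r^2=\|h\|_2^2+r^2\sup_{|Y|\le1}\|L_Yh\|_2^2 .
$$
For $x\in G$ define $A_x=A_x^h:L^2(E)\to E$ by
$$A_x\varphi=(R(h)\varphi)(x)=\int_Gh(g)\varphi(xg)\,dg.$$
Then $A_{\gamma x}=\rho(\gamma)A_x$. If the fibres of $xB_r\to\Gamma\backslash G$ have at most $\nu$ elements, the Cauchy--Schwarz inequality bounds the operator norm:
\begin{equation}\label{opnorm}
\|A_x\|^2\le\nu\,\|h\|_2^2 .
\end{equation}
If $\Pi_\cW$ is the orthogonal projection onto a closed subspace $\cW\subset L^2(E)$, then summing over an orthonormal basis of $\cW$ gives
\begin{equation}\label{hs}
\|R(h)\Pi_\cW\|_{\HS}^2=\int_{\Gamma\backslash G}\|A_x\Pi_\cW\|_{\HS}^2\,dx .
\end{equation}

\begin{Lem}\label{majorant} There is an integrable function $\Phi$ on $\Gamma\backslash G$ such that, for all $\Gamma'$, all $0<r\le1$, all $h$ supported in $B_r$ and all $x$,
$$
\|A_x\Pi\|_{\HS}^2\le\Phi(x)\,|h|_r^2\,\dim E .
$$
\end{Lem}

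\begin{proof} Let $x=pak$ lie in one of the Siegel sets which cover $\Gamma\backslash G$. Let $y=\max_{\alpha\in\Sigma_0}a^\alpha$, attained at $\alpha$. Write
$$
D_x=A_x\Pi,\qquad \eta=(ry)^{-1},\qquad M=V_r(a)\,|h|_r^2 .
$$
By Lemma \ref{overlap} and \eqref{opnorm}, $\|D_x\|^2\le CM$. We claim that
\begin{equation}\label{decay}
\|D_x\|_{\HS}^2\le CM\min(1,\eta^{2/3})\dim E .
\end{equation}
This is clear for $\eta\ge1$, so assume $\eta<1$.

Let $n=\exp Z$ lie in a fixed compact subset of $N_\alpha$, and put $Y=\Ad(x^{-1})Z$. Every root in $\fn_\alpha$ involves $\alpha$, so $|Y|\le C/y$. We have
$$\frac d{dt}A^h_{\exp(tZ)x}=A^{L_Yh}_{\exp(tZ)x}.$$
For $0\le t\le1$ the points $\exp(tZ)x$ lie in a fixed Siegel set and have the same component $a$. So Lemma \ref{overlap} and \eqref{opnorm} give
\begin{equation}\label{shift}
\|D_{nx}-D_x\|^2\le CM\eta^2 .
\end{equation}

Write $\Gamma\cap N_\alpha=u_1^{\bbZ}\cdots u_m^{\bbZ}$, and let $e_j$ be the orthogonal projection of $E$ onto the vectors fixed by $u_j$. Split the other eigenvalues $z$ of $\rho(u_j)$ according to whether $|1-z|\le s$ or $|1-z|>s$. Since $(\rho(u_j)-1)D_x=D_{u_jx}-D_x$, Lemma \ref{roots} and \eqref{shift} give
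\begin{align*}
\|(1-e_j)D_x\|_{\HS}^2&\le s\,\|D_x\|^2\dim E+s^{-2}\|D_{u_jx}-D_x\|_{\HS}^2\\
&\le CM(s+\eta^2s^{-2})\dim E .
\end{align*}
Take $s=\eta^{2/3}$. For $\gamma=u_1^{k_1}\cdots u_m^{k_m}$, telescoping yields
$$
\|(\rho(\gamma)-1)D_x\|_{\HS}\le\sum_j\|(\rho(u_j)^{k_j}-1)D_x\|_{\HS}\le2\sum_j\|(1-e_j)D_x\|_{\HS}.
$$
Every $n\in N_\alpha$ is $\gamma n_0$ with $\gamma\in\Gamma\cap N_\alpha$ and $n_0$ in a fixed compact set, and
$$D_{nx}-D_x=\rho(\gamma)(D_{n_0x}-D_x)+(\rho(\gamma)-1)D_x.$$
Hence $\|D_{nx}-D_x\|_{\HS}^2\le CM\eta^{2/3}\dim E$ for \emph{all} $n\in N_\alpha$. By cuspidality, the mean of $D_{nx}$ over $(\ker\rho\cap N_\alpha)\backslash N_\alpha$ is zero. This proves \eqref{decay}.

Finally, the factors $a^{-\beta}+r$ are bounded, and one of them is $y^{-1}+r$. Therefore
$$
V_r(a)\min(1,\eta^{2/3})\prod_\beta a^{-\beta}\le C\bigl(y^{-1}+r^{1/3}y^{-2/3}\bigr)\le C'y^{-2/3}.
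$$
The right side is independent of $r$ and integrable over $A_0(t)$. So we may take for $\Phi$ a constant multiple of the sum, over our Siegel sets, of the push-forwards of $y^{-2/3}\prod_\beta a^\beta$ to $\Gamma\backslash G$.
\end{proof}

Cuspidality was used only once in this proof. The same bound at $x$ therefore holds for $A_x\Pi_\cW$, provided that $(R(h)\varphi)_{P_\alpha}(x)=0$ for all $\varphi\in\cW$.

By \eqref{hs} and Lemma \ref{majorant}, the operators $R(h)\Pi$ are Hilbert--Schmidt. This recovers the fact that $L^2_{cusp}(\Gamma'\backslash G)$ decomposes discretely with finite multiplicities.

\medskip

Next we choose test functions. The space $L^2(G)(\delta)$ is the space of sections of a homogeneous vector bundle of rank $(\dim\delta)^2$ on $X$, on which $\Delta$ is the connection Laplacian plus a constant. The short time asymptotics of the heat kernel and Karamata's theorem give
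\begin{equation}\label{localweyl}
\mu_\delta(\hat G(\delta,T))\sim c_\delta T^d .
\end{equation}
Let $f$ be an even real Schwartz function whose Fourier transform is supported in $[-b,b]$, and let $T\ge b$. By finite propagation speed \cite{CGT}, the composition of $f(\sqrt\Delta/T)$ with the projection to the $K$-type $\delta$ is given by a function $h_T\in C_c^\infty(G)$ supported in $B_{b/T}$. The operator $\pi(h_T)$ is $f(\sqrt{\lambda(\pi,\delta)}/T)$ times the projection onto $\pi(\delta)$. For $w\in\pi(\delta)$ and $|Y|\le1$ we have $\|\pi(Y)w\|^2\le\lambda(\pi,\delta)\|w\|^2$. Hence the Plancherel formula and \eqref{localweyl} give
\begin{equation}\label{norms}
\|h_T\|_2^2\sim c_\delta T^d\cdot d\int_0^\infty f(t)^2t^{d-1}dt,\qquad |h_T|_{b/T}^2=O(T^d).
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}(i)] Let $N(T)$ be the number of eigenvalues $\le T^2$ of $\Delta$ on $L^2_{cusp}(\Gamma'\backslash G)(\delta)$. Thus
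$$N(T)=\vol(\Gamma\backslash G)\,\mu_{\Gamma',\delta}(\hat G(\delta,T))\dim E.$$

Choose $f$ with $f^2\ge1$ on $[-1,1]$ and $d\int_0^\infty f^2t^{d-1}dt<1+\varepsilon/2$. Let $\Omega\subset\Gamma\backslash G$ be compact. Since $\Gamma$ is torsion free, $xB_{b/T}$ injects into $\Gamma\backslash G$ for all $x\in\Omega$ once $T$ is large. Then \eqref{opnorm}, \eqref{hs} and Lemma \ref{majorant} give
$$
\frac{N(T)}{\dim E}\le\frac{\|R(h_T)\Pi\|_{\HS}^2}{\dim E}\le\vol(\Gamma\backslash G)\|h_T\|_2^2+|h_T|_{b/T}^2\int_{\Omega^c}\Phi .
$$
By \eqref{norms}, the upper bound follows on taking first $\Omega$ and then $T_0$ large.

For the lower bound, choose a relatively compact open set $U\subset X$ with smooth boundary which injects into $\Gamma\backslash X$ and satisfies $\vol U\ge(1-\varepsilon/2)\vol(\Gamma\backslash X)$. Let $N_U(T)\sim c_\delta\vol(U)T^d$ count the Dirichlet eigenvalues $\le T^2$ of $\Delta$ on our bundle over $U$. A section supported in $U$, tensored with a vector of $E_c$, extends by $\Gamma$-equivariance to an element of $L^2(E_c)(\delta)$. The extension preserves the norm and the quadratic form of $\Delta$. By Lemma \ref{cuspidal} and the min-max principle, $N(T)\ge N_U(T)\dim E_c$. Since $U$ does not depend on $\Gamma'$, this gives the lower bound.
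\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)] Choose $f$ with $|f|\le f(0)=1$, and let $h=h_S$ with $S\ge b$. Let $\nu_n$ and $\nu$ be the finite measures obtained by multiplying $\mu_{\Gamma_n,\delta}$ and $\mu_\delta$ by $f(\sqrt{\lambda(\pi,\delta)}/S)^2$. Write $E_n$, $\rho_n$, $\Pi_n$ for the objects attached to $\Gamma_n$. For $q$ in the unitization of $C^*(G)$, put
\begin{align*}
w_n(q)&=\vol(\Gamma_n\backslash G)^{-1}\sum_\pi m_{\Gamma_n}(\pi)\tr\bigl(\pi(h)\pi(q)\pi(h)^*\bigr)\\
&=\frac1{\vol(\Gamma\backslash G)}\int_{\Gamma\backslash G}\frac{\tr(A_x\Pi_nR(q)A_x^*)}{\dim E_n}\,dx,\\
w(q)&=\int_{\hat G}\tr\bigl(\pi(h)\pi(q)\pi(h)^*\bigr)\,d\mu_{Pl}(\pi).
\end{align*}
If $q=1$ or $q\in C_c^\infty(G)$, then
$$
\tr(A_xR(q)A_x^*)=\sum_{\gamma\in\Gamma}(h*q*h^*)(x^{-1}\gamma x)\,\tr\rho_n(\gamma).
$$
The sum is finite. So Assumption \ref{assumptions}(i) and the Plancherel formula give, for each $x$,
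\begin{equation}\label{pointwise}
\tr(A_xR(q)A_x^*)/\dim E_n\longrightarrow w(q).
\end{equation}
By \eqref{opnorm} and density, \eqref{pointwise} holds for all $q$. For $q\ge0$, inserting $\Pi_n$ can only decrease the trace, since $\Pi_n$ commutes with $R(q)$. Lemma \ref{majorant} supplies an integrable majorant, so Fatou's lemma gives $\limsup w_n(q)\le w(q)$.

Let $Z\subset\hat G$ be closed. Let $(q_j)$, with $0\le q_j\le1$, be an approximate unit of the ideal $\bigcap_{\pi\in Z}\ker\pi$. Then $\pi(1-q_j)=1$ for $\pi\in Z$, while $\pi(1-q_j)\to0$ strongly for $\pi\notin Z$. Therefore
\begin{equation}\label{closed}
\limsup_n\nu_n(Z)\le\lim_jw(1-q_j)=\nu(Z).
\end{equation}

Now add Assumption \ref{assumptions}(ii). By Lemma \ref{cuspidal}, $A_x(1-\Pi_n)$ takes values in $E_{n,c}^\perp$, so
$$\|A_x(1-\Pi_n)\|_{\HS}^2\le(1-\theta(\Gamma_n))\,\|A_x\|^2\dim E_n .$$
Together with \eqref{pointwise} for $q=1$ and dominated convergence, this gives $\nu_n(\hat G)\to\nu(\hat G)$. By \eqref{closed} we then have $\liminf\nu_n(O)\ge\nu(O)$ for every open set $O$.

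Take $Z=\overline A$ and $O=A^\circ$, and let $S\to\infty$. The weight $f(\sqrt\lambda/S)^2$ is at most $1$ and tends to $1$ uniformly on $A$. Both assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(iii)] Fix disjoint cusp neighborhoods $\{t>t_0\}$ in $\Gamma\backslash G$, where $t$ is arc length along $A_0$. Divide a constant term of type $\delta$ by the square root of the modulus character of $P_0$. It becomes a function of $t$ with values in $L^2(K)(\delta)\otimes E^{\Gamma\cap N_0}$, and the measure becomes a multiple of $dt$. On such functions $\Delta$ acts as $-d^2/dt^2+Q$, where $Q$ is a Hermitian operator on $L^2(K)(\delta)$ independent of $\Gamma'$.

Let $\sigma_1<\dots<\sigma_l$ be the eigenvalues of the operators $Q$ at all the cusps of $\Gamma$, and put $\sigma_0=-\infty$. The constant terms of a square integrable eigenfunction with eigenvalue $\lambda$ involve only the eigenvalues $\sigma_j>\lambda$. In particular, eigenfunctions with $\lambda\ge\sigma_l$ are cuspidal.

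Let $\mathcal R$ be spanned by finitely many eigenfunctions of type $\delta$ which are orthogonal to the cusp forms and have eigenvalues in $[\sigma_{j-1},\sigma_j)$. By Lemma \ref{cuspidal}, $\mathcal R\subset L^2(E_c^\perp)$. Let $\mathcal R_0\subset\mathcal R$ be the subspace on which all constant terms vanish at $t=t_0$. Since $E^{\Gamma\cap N_0}\subset E_c^\perp$, its codimension is $O(\dim E_c^\perp)$.

Write $\varphi\in\mathcal R_0$ as $\varphi'+\varphi''$, where $\varphi''$ equals the constant term in each cusp neighborhood and is zero elsewhere. Both summands lie in the domain of the quadratic form $\mathcal Q$ of $\Delta$, and they are orthogonal for the inner product and for $\mathcal Q$. For $\varphi\neq0$ we have
$$\mathcal Q(\varphi)<\sigma_j\|\varphi\|^2,\qquad \mathcal Q(\varphi'')\ge\sigma_j\|\varphi''\|^2,$$
and so $\mathcal Q(\varphi')<\sigma_j\|\varphi'\|^2$. Thus $\varphi\mapsto\varphi'$ is injective. Its image $\cW$ lies in $L^2(E_c^\perp)(\delta)$, and $\mathcal Q\le\sigma_l\|\cdot\|^2$ on $\cW$.

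Take $h=h_S$ with $f(0)=1$. Since $|f(s)-1|\le C|s|$, we can fix $S$, independent of $\Gamma'$, with $\|R(h)\psi-\psi\|\le\frac12\|\psi\|$ for $\psi\in\cW$. Then $\dim\cW\le4\|R(h)\Pi_\cW\|_{\HS}^2$.

The constant terms of the functions in $\cW$ vanish for $t>t_0$. So, outside any sufficiently large compact set $\Omega$, the remark after Lemma \ref{majorant} applies to $A_x\Pi_\cW$. On $\Omega$ this operator has bounded norm and rank at most $\dim E_c^\perp$. By \eqref{hs},
$$
\frac{\dim\mathcal R}{\dim E}\le C_\Omega\,(1-\theta(\Gamma'))+C\int_{\Omega^c}\Phi ,
$$
with $C$ independent of $\Omega$. Take the supremum over $\mathcal R$ and sum over $j$. Then put $\Gamma'=\Gamma_n$, let $n\to\infty$, and let $\Omega$ exhaust $\Gamma\backslash G$.
\end{proof}

\section{Finite groups of Lie type, finite quotients, and cusp forms}\label{sec-finite}

Let $\bG$ be the adjoint Chevalley group scheme over $\bbZ$ with complex Lie algebra $\mathfrak g\otimes\bbC$, so that $\Ad(G)\subset\bG(\bbC)$. Let $W$ be its Weyl group and $\ell$ its rank.

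\subsection{Cuspidal representations}
A representation of $\bG(\bbF_p)$ is \emph{cuspidal} if it has no non-zero vector fixed by the unipotent radical of a proper parabolic subgroup. Let $\kappa_p$ be the relative dimension of the largest cuspidal subrepresentation of $\bbC[\bG(\bbF_p)]$.

\begin{Lem}\label{dl} For all large $p$ we have $\kappa_p\ge\kappa:=1/(2|W|)$.
\end{Lem}

\begin{proof} Let $\bT$ be a Coxeter torus over $\bbF_p$. It lies in no proper rational parabolic subgroup. By \cite{DL}, Theorems 6.8, 7.1 and 8.3, each character of $\bT(\bbF_p)$ in general position gives an irreducible cuspidal representation of degree $|\bG(\bbF_p)|_{p'}/|\bT(\bbF_p)|$, and at most $|W|$ characters give the same one.

Let $w\ne1$ lie in the rational Weyl group of $\bT$. It fixes as many characters of $\bT(\bbF_p)$ as elements. These elements lie in a subgroup of dimension at most $\ell-1$ with boundedly many components, so there are $O(p^{\ell-1})$ of them. Since $|\bT(\bbF_p)|\sim p^\ell$, almost all characters are in general position. Summing the squares of the degrees gives
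$$
\kappa_p\ge\frac{1-o(1)}{|W|}\cdot\frac{|\bG(\bbF_p)|_{p'}^2}{|\bT(\bbF_p)|\,|\bG(\bbF_p)|}=\frac{1-o(1)}{|W|}.\qedhere
$$
\end{proof}

\subsection{Reduction of a lattice modulo a prime}

\begin{Prop}\label{reduction} There is a set $\mathcal P$ of primes of positive density, and for $p\in\mathcal P$ a homomorphism $r_p:\Gamma\to\bG(\bbF_p)$, with the following property. For every cuspidal $P$, the group $r_p(\Gamma\cap N_P)$ is the full unipotent radical of a proper parabolic subgroup of $\bG(\bbF_p)$.
\end{Prop}

\begin{proof} It suffices to treat representatives $P$ of the finitely many $\Gamma$-conjugacy classes. For each of them choose $g_P\in\bG(\bbC)$ such that $g_P^{-1}\Ad(N_P)g_P$ is a real form of $\bU_P(\bbC)$, where $\bU_P$ is the unipotent radical of a proper standard parabolic subgroup of $\bG$.

The level of a root in $\bU_P$ is the sum of its coefficients at the simple roots outside the Levi factor. Let $\bU_P^j$ be the product of the root subgroups of level at least $j$. The quotients $\bU_P^j/\bU_P^{j+1}$ are vector groups over $\bbZ$, and over $\bbC$ the groups $\bU_P^j$ form the lower central series.

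The group $\Gamma$ meets the $j$-th term of the lower central series of $N_P$ in a lattice. Hence, for each $j$, we can choose elements of $g_P^{-1}\Ad(\Gamma\cap N_P)g_P$ which lie in $\bU_P^j(\bbC)$ and map to a basis of $(\bU_P^j/\bU_P^{j+1})(\bbC)$. Let $D\neq0$ be the product of the determinants of these bases, over all $P$ and $j$.

The lattice $\Gamma$ is finitely generated. So there is a finitely generated ring $\mathcal O\subset\bbC$ which contains $D^{-1}$ and for which $\bG(\mathcal O)$ contains $\Ad(\Gamma)$ and all the $g_P$. By the Nullstellensatz, $\mathcal O$ has a homomorphism to a number field. Hence it has a homomorphism to $\bbF_p$ for all but finitely many of the primes $p$ which split completely in that field. These primes form the set $\mathcal P$, and the homomorphism defines $r_p$.

After conjugation by the reduction of $g_P$, the group $r_p(\Gamma\cap N_P)$ lies in $\bU_P(\bbF_p)$. Since $D$ remains invertible, the chosen elements reduce to a basis of each $\bU_P^j(\bbF_p)/\bU_P^{j+1}(\bbF_p)$. Over a prime field, a basis generates the vector space as a group. So the image is all of $\bU_P(\bbF_p)$.
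\end{proof}

We do not need $r_p$ to be surjective. From now on we discard the finitely many $p\in\mathcal P$ with $\kappa_p<\kappa$.

\section{Examples of sequences satisfying Assumptions \ref{assumptions}}\label{sec-examples}

\begin{Prop}\label{many} Let $\Lambda\subset\Gamma$ be normal of finite index, and let $\Sigma\subset\mathcal P$ be a finite set of primes not dividing $[\Gamma:\Lambda]$. Then $\Gamma'=\Lambda\cap\bigcap_{p\in\Sigma}\ker r_p$ satisfies
$$\theta(\Gamma')\ge1-(1-\kappa)^{|\Sigma|}.$$
\end{Prop}

\begin{proof} The group $\Gamma/\Gamma'$ embeds in $\mathcal G=\Gamma/\Lambda\times\prod_{p\in\Sigma}\bG(\bbF_p)$. So, as a representation of $\Gamma$, the space $\bbC[\mathcal G]$ is a multiple of $E$. Let $F_p\subset\bbC[\mathcal G]$ be the largest subspace on which the factor $\bG(\bbF_p)$ acts by a cuspidal representation. It is $\mathcal G$-stable.

Let $P$ be cuspidal. A Sylow $p$-subgroup of the image of $\Gamma\cap N_P$ in $\mathcal G$ projects onto the $p$-group $r_p(\Gamma\cap N_P)$. It projects trivially to the other factors, because there the image has order prime to $p$. By Proposition \ref{reduction}, the space $F_p$ has no non-zero vector fixed by $\Gamma\cap N_P$. It is therefore orthogonal to all such vectors in $\bbC[\mathcal G]$.

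Hence $\theta(\Gamma')$ is at least the relative dimension of $\sum_pF_p$, which is $1-\prod_p(1-\kappa_p)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tower}] List the normal subgroups of finite index as $\Lambda_1,\Lambda_2,\dots$, and put $\Gamma_0=\Gamma$. Define $\Gamma_n$ by Proposition \ref{many}, with $\Lambda=\Gamma_{n-1}\cap\Lambda_n$ and $|\Sigma|=n$. The sequence is cofinal, and $\theta(\Gamma_n)\to1$. Since $\Gamma$ is residually finite, each $\gamma\neq1$ acts on $\Gamma_n\backslash\Gamma$ without fixed points for large $n$.
\end{proof}

\begin{Cor}\label{index} For small $\varepsilon>0$ there is a normal subgroup $\Gamma'$ with $\theta(\Gamma')\ge1-\varepsilon$ and $[\Gamma:\Gamma']\le(1/\varepsilon)^{C\log\log(1/\varepsilon)}$.
\end{Cor}

\begin{proof} Take $\Lambda=\Gamma$, and let $\Sigma$ consist of the first $m=\lceil\kappa^{-1}\log(1/\varepsilon)\rceil$ primes of $\mathcal P$. They are $O(m\log m)$, so the index is at most $\exp(O(m\log m))$.
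\end{proof}

We also obtain, for every lattice, a quantitative counterpart of the existence theorem for newforms in \cite{MM}.

\begin{Cor}\label{new} The tower of Theorem \ref{tower} can be chosen with the following property. For all $n\ge2$, all $\delta$ and all large $T$, the operator $\Delta$ has at least $(1-2^{-n})c_\delta\vol(\Gamma_n\backslash G)T^d$ eigenvalues $\le T^2$ on the $\delta$-isotypic part of the orthogonal complement of $L^2_{cusp}(\Gamma_{n-1}\backslash G)$ in $L^2_{cusp}(\Gamma_n\backslash G)$.
\end{Cor}

\begin{proof} Pass to a subsequence for which $\theta(\Gamma_n)-[\Gamma_{n-1}:\Gamma_n]^{-1}>1-2^{-n}$. Apply the lower bound of Theorem \ref{main}(i) to $\Gamma_n$ and the upper bound to $\Gamma_{n-1}$.
\end{proof}

These results apply in particular to the non-arithmetic lattices of Gromov and Piatetski-Shapiro in $SO(m,1)$, and to those of Deligne and Mostow in $SU(2,1)$ and $SU(3,1)$. In some cases the subgroups can be written down directly.

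\begin{itemize}
\item[$\bullet$] Let $\Gamma\subset SL_2(\bbZ)$ be torsion free of finite index, congruence or not. For odd $p$, the cuspidal part of $\bbC[SL_2(\bbF_p)]$ has relative dimension $(p-1)/(2p+2)\ge1/4$. The proof of Proposition \ref{many}, with $\mathcal G=SL_2(\bbZ/n\bbZ)$, gives $\theta(\Gamma\cap\Gamma(n))\ge1-(3/4)^{m}$. Here $m$ is the number of primes larger than $[SL_2(\bbZ):\Gamma]$ which divide $n$ exactly once. So the groups $\Gamma\cap\Gamma(n)$ satisfy Assumptions \ref{assumptions} as $n\to\infty$ through a set of density one.
\smallskip
\item[$\bullet$] Let $\Gamma\subset PSL_2(\bbC)$ be a hyperbolic knot group, and let $\Gamma'$ correspond to the $n$-fold cyclic cover. A meridian generates $\Gamma/\Gamma'$, so $\theta(\Gamma')=1-1/n$. These groups satisfy only the second assumption, but parts (i) and (iii) of Theorem \ref{main} apply to them.
\end{itemize}

\section{Some additional results for arithmetic groups}\label{sec-hecke}

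In this section $k$ is a number field and $H$ is a simply connected, absolutely almost simple, $k$-isotropic group. Put $H_\infty=H(k\otimes\bbR)$, and let $\Gamma\subset H(k)$ be any arithmetic subgroup, possibly with torsion.

Let $\hat H$ be the completion of $H(k)$ with respect to all arithmetic subgroups. It is locally compact, and by strong approximation there is an exact sequence
$$
1\longrightarrow C\longrightarrow\hat H\longrightarrow H(\bbA_f)\longrightarrow1,
$$
where $C$ is the profinite congruence kernel. Let $C_0$ be the closure of $[C,\hat H]$. The quotient $C/C_0$ is dual to the metaplectic kernel. It is finite, and it is trivial for $SL_2$ over $\bbQ$ (see \cite{PRap}). Let $\hat\Gamma$ be the closure of $\Gamma$ in $\hat H$, and set
$$\Gamma^\natural=H(k)\cap\hat\Gamma C_0.$$
When $C_0=C$, this is the congruence closure of $\Gamma$.

\begin{Thm}\label{hecke} The Hecke algebra of $(H(k),\Gamma)$ is the product of the Hecke algebra of $(H(k),\Gamma^\natural)$ and a finite dimensional algebra. All but finitely many double cosets $\Gamma g\Gamma$ annihilate the orthogonal complement of $L^2(\Gamma^\natural\backslash H_\infty)$ in $L^2(\Gamma\backslash H_\infty)$.
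\end{Thm}

We use two known results. Let $v$ be a finite place, and let $S$ consist of $v$ and the infinite places.
\begin{itemize}
\item[(a)] Every $S$-arithmetic subgroup of $H(k)$ is an $S$-congruence subgroup. Indeed, the $S$-rank is at least two, so the $S$-congruence kernel is central \cite{Ser, Rag2}. It is then trivial, because $S$ contains a finite place at which $H$ is isotropic \cite{PRag}. See \cite{PRap} for an account.
\item[(b)] Every proper normal subgroup of $H(k_v)$ is central, and every proper open subgroup is compact \cite{Pra}.
\end{itemize}
Let $\hat H_v$ be the inverse image of $H(k_v)$ in $\hat H$. It is a closed normal subgroup containing $C$.

\begin{Lem}\label{csp} Let $J\subset\hat H$ be an open compact subgroup. Every continuous homomorphism from $\hat H_vJ$ to a finite group is trivial on $\hat H_v$.
\end{Lem}

\begin{proof} The kernel meets $H(k)$ in an $S$-arithmetic subgroup. By (a), it contains $H(k)\cap\hat H_vJ'$ for some open subgroup $J'\subset J$. This intersection is dense in $\hat H_vJ'$.
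\end{proof}

\begin{Lem}\label{stabilizer} Let $\tau$ be an irreducible continuous representation of $C$ which is non-trivial on $C_0$. Then the stabilizer $J_\tau\subset\hat H$ of the class of $\tau$ is open and compact.
\end{Lem}

\begin{proof} Choose an open normal subgroup $J$ of $\hat\Gamma C$ with $J\cap C\subset\ker\tau$. It acts trivially on $C/\ker\tau$. So $J_\tau$ contains $JC$ and is open.

Suppose that $J_\tau$ is not compact, and let $L$ be its image in $H(\bbA_f)$. Being open, $L$ contains a maximal compact subgroup of $H(k_v)$ for almost all $v$. If all the projections of $L$ were compact, then $L$ would be compact. So, by (b), $L$ projects onto some $H(k_v)$. Then $L\cap H(k_v)$ is open and normal in $H(k_v)$, and (b) gives $J_\tau\supset\hat H_v$.

Apply Lemma \ref{csp} to the conjugation action of $\hat H_vJ$ on the finite group $C/\ker\tau$. It shows that $\hat H_v$, and in particular $C$, acts trivially. Hence $\tau$ is a character fixed by $\hat H_v$.

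Now let $g\in\hat H$ have trivial component at $v$. For $y\in\hat H_v$ the commutator $gyg^{-1}y^{-1}$ lies in $C$. Since $\hat H_v$ fixes $\tau$, the formula
$$\chi(y)=\tau(gyg^{-1}y^{-1})$$
defines a continuous character of $\hat H_v$ of finite order. Choose an open compact subgroup $J'$ which fixes $\chi|_C$ and satisfies $\chi(J'\cap\hat H_v)=1$. For $j\in J'$, the function $y\mapsto\chi(jyj^{-1})\chi(y)^{-1}$ is a character of the perfect group $H(k_v)$, so it is trivial. Therefore $\chi$ extends to a character of $\hat H_vJ'$ which is trivial on $J'$. By Lemma \ref{csp}, $\chi=1$. Restricting to $C$, we see that $g$ fixes $\tau$.

These elements $g$, together with $\hat H_v$, generate $\hat H$. So $\tau$ is trivial on $C_0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hecke}] By density, the Hecke algebra of $(H(k),\Gamma)$ is the Hecke algebra $\mathcal H$ of $(\hat H,\hat\Gamma)$. Let $e$ and $e_0$ be the Haar probability measures of $\hat\Gamma$ and $C_0$. Since $C_0$ is normal, $e_0$ is a central idempotent, and $\mathcal H=e_0\mathcal H\times(1-e_0)\mathcal H$. The first factor is the Hecke algebra of $(\hat H,\hat\Gamma C_0)$, which is that of $(H(k),\Gamma^\natural)$.

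Let $\mathcal T$ be the set of irreducible representations of $C$ which are non-trivial on $C_0$ and have a non-zero vector fixed by the open subgroup $\hat\Gamma\cap C$. It is finite. Write $e_\tau$ for the central idempotent of $C$ attached to $\tau$. Then
$$
(1-e_0)\,e\,g\,e=\sum_{\tau,\tau'\in\mathcal T}e\,e_\tau\,g\,e_{\tau'}\,e .
$$
A term on the right vanishes unless $g$ carries $\tau'$ to $\tau$. By Lemma \ref{stabilizer}, such $g$ form a compact set, which meets only finitely many double cosets of $\hat\Gamma$. Hence $(1-e_0)\mathcal H$ is finite dimensional.

Finally, let $V$ be the union of the spaces $L^2(\Gamma'\backslash H_\infty)$ over all arithmetic $\Gamma'$, each taken with its probability measure. Left translation by $H(k)$ extends to a smooth unitary action of $\hat H$ on $V$. On $L^2(\Gamma\backslash H_\infty)=eV$, the idempotent $e_0$ is the orthogonal projection onto $L^2(\Gamma^\natural\backslash H_\infty)$. The second assertion follows.
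\end{proof}

The proof also gives a theory of newforms for the space $(1-e_0)V$.

\begin{Cor}\label{induced} We have $(1-e_0)V=\bigoplus_\tau V_\tau$, where $\tau$ runs over the irreducible representations of $C$ which are non-trivial on $C_0$, and $V_\tau$ is the $\tau$-isotypic subspace. Each $\Gamma_\tau=H(k)\cap J_\tau$ is an arithmetic group preserving $V_\tau$, and the translates $gV_\tau$, for $g\in H(k)/\Gamma_\tau$, are mutually orthogonal. Thus $(1-e_0)V$ is a direct sum of representations of $H(k)$ induced from arithmetic subgroups.
\end{Cor}

\begin{proof} We have $gV_\tau=V_{g\tau}$. Now apply Lemma \ref{stabilizer}.
\end{proof}

The second assertion of Theorem \ref{hecke} remains true when $g$ runs over the whole commensurator of $\Gamma$ in $H_\infty$. For $SL_2(\bbZ)$ this includes the operators $T_p$. Indeed, the commensurator acts on $H$ by $k$-automorphisms, so it permutes the representations $\tau$ and the spaces $V_\tau$. The stabilizer of $\tau$ normalizes the lattice $\Gamma_\tau$, and therefore contains it with finite index. The proof then goes through unchanged.

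\begin{thebibliography}{99}

\bibitem{ABB} M. Abert, N. Bergeron, I. Biringer, T. Gelander, N. Nikolov, J. Raimbault, I. Samet, \emph{On the growth of $L^2$-invariants for sequences of lattices in Lie groups}, Ann. of Math. 185 (2017).

\bibitem{Ber} G. Berger, \emph{Hecke operators on noncongruence subgroups}, C. R. Acad. Sci. Paris 319 (1994).

\bibitem{Bor} A. Borel, \emph{Introduction aux groupes arithm\'etiques}, Hermann, 1969.

\bibitem{CGT} J. Cheeger, M. Gromov, M. Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. 17 (1982).

\bibitem{DW} D. DeGeorge, N. Wallach, \emph{Limit formulas for multiplicities in $L^2(\Gamma\backslash G)$}, I and II, Ann. of Math. 107 (1978) and 109 (1979).

\bibitem{DH1} A. Deitmar, W. Hoffmann, \emph{Spectral estimates for towers of noncompact quotients}, Canad. J. Math. 51 (1999).

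\bibitem{DH2} A. Deitmar, W. Hoffmann, \emph{On limit multiplicities for spaces of automorphic forms}, Canad. J. Math. 51 (1999).

\bibitem{DL} P. Deligne, G. Lusztig, \emph{Representations of reductive groups over finite fields}, Ann. of Math. 103 (1976).

\bibitem{Del} P. Delorme, \emph{Formules limites et formules asymptotiques pour les multiplicit\'es dans $L^2(G/\Gamma)$}, Duke Math. J. 53 (1986).

\bibitem{Don} H. Donnelly, \emph{On the cuspidal spectrum for finite volume symmetric spaces}, J. Differential Geom. 17 (1982).

\bibitem{FL} T. Finis, E. Lapid, \emph{An approximation principle for congruence subgroups II: application to the limit multiplicity problem}, Math. Z. 289 (2018).

\bibitem{FLM} T. Finis, E. Lapid, W. M\"uller, \emph{Limit multiplicities for principal congruence subgroups of $GL(n)$ and $SL(n)$}, J. Inst. Math. Jussieu 14 (2015).

\bibitem{GR} H. Garland, M. S. Raghunathan, \emph{Fundamental domains for lattices in ($\bbR$-)rank 1 semisimple Lie groups}, Ann. of Math. 92 (1970).

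\bibitem{LV} E. Lindenstrauss, A. Venkatesh, \emph{Existence and Weyl's law for spherical cusp forms}, Geom. Funct. Anal. 17 (2007).

\bibitem{Luck} W. L\"uck, \emph{Approximating $L^2$-invariants by their finite-dimensional analogues}, Geom. Funct. Anal. 4 (1994).

\bibitem{Luo} W. Luo, \emph{Nonvanishing of $L$-values and the Weyl law}, Ann. of Math. 154 (2001).

\bibitem{Mar} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{MM} A. Moy, G. Mui\'c, \emph{On the cusp forms of congruence subgroups of an almost simple Lie group}, arXiv preprint, 2012.

\bibitem{Muic} G. Mui\'c, \emph{Spectral decomposition of compactly supported Poincar\'e series and existence of cusp forms}, Compositio Math. 146 (2010).

\bibitem{Mul} W. M\"uller, \emph{Weyl's law for the cuspidal spectrum of $SL_n$}, Ann. of Math. 165 (2007).

\bibitem{PS} R. Phillips, P. Sarnak, \emph{On cusp forms for co-finite subgroups of $PSL(2,\bbR)$}, Invent. Math. 80 (1985).

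\bibitem{Pra} G. Prasad, \emph{Elementary proof of a theorem of Bruhat--Tits--Rousseau and of a theorem of Tits}, Bull. Soc. Math. France 110 (1982).

\bibitem{PRag} G. Prasad, M. S. Raghunathan, \emph{On the congruence subgroup problem: determination of the ``metaplectic kernel''}, Invent. Math. 71 (1983).

\bibitem{PRap} G. Prasad, A. Rapinchuk, \emph{Developments on the congruence subgroup problem after the work of Milnor, Bass and Serre}, in Collected Papers of John Milnor V, Amer. Math. Soc., 2010.

\bibitem{Rag1} M. S. Raghunathan, \emph{Discrete subgroups of Lie groups}, Springer, 1972.

\bibitem{Rag2} M. S. Raghunathan, \emph{On the congruence subgroup problem}, I, Publ. Math. IH\'ES 46 (1976); II, Invent. Math. 85 (1986).

\bibitem{Sav} G. Savin, \emph{Limit multiplicities of cusp forms}, Invent. Math. 95 (1989).

\bibitem{Sel} A. Selberg, \emph{Harmonic analysis} (G\"ottingen lectures), in Collected Papers I, Springer, 1989.

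\bibitem{Ser} J.-P. Serre, \emph{Le probl\`eme des groupes de congruence pour $SL_2$}, Ann. of Math. 92 (1970).

\bibitem{Tho} J. G. Thompson, \emph{Hecke operators and noncongruence subgroups} (with a letter from J.-P. Serre), in Group Theory (Singapore, 1987), de Gruyter, 1989.

\end{thebibliography}

\end{document}
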